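\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\LL}{\mathbf L}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Xb}{\overline X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
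\newcommand{\cO}{\mathcal O}
\newcommand{\sB}{\mathscr B}
\newcommand{\sR}{\mathscr R}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Camp}{Camp}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lc}{lc}

\begin{document}

\title[Campana curves and complete intersection Cox rings]{Motivic counting of Campana curves\\ on orbifolds whose Cox ring\\ is a complete intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the motivic Batyrev--Manin--Peyre principle, in the weight topology, for rational Campana curves through a very general point of a complex orbifold whose Cox ring is a complete intersection with log discrepancies at least $3$ along its singular locus. This covers all smooth complete intersections of ample hypersurfaces in products of projective spaces, with any normal crossings boundary, as soon as the log Fano indices exceed $2$. The main step is an equidistribution theorem for the cohomology of spaces of polynomial solutions, proved without the circle method.
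\end{abstract}

\subjclass[2020]{14H10, 14E18, 14J45, 14F20, 11G50}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

We study rational curves on a smooth complex projective variety which are required to meet a normal crossings divisor with high multiplicity wherever they meet it. The motivic Batyrev--Manin--Peyre principle predicts the class of the moduli space of these \emph{Campana curves} when their degree is large. Faisant \cite{Fai25} lifts curves on any Mori Dream Space to the universal torsor. He deduces the principle for toric varieties, whose Cox rings are polynomial rings. What remains is to count the lifts when the Cox ring has relations.

We do this for curves through a very general point, when the relations form a complete intersection with mild singularities. The equations may have any degree and need not be general. There are two main results. Theorem~\ref{intro-equi} says that polynomial solutions of the equations are equidistributed in a cohomological sense. Theorem~\ref{intro-main} is the resulting count of Campana curves.

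\subsection*{Orbifold Cox rings}

Let $X$ be a smooth complex projective variety of dimension $n$, with $\Pic(X)$ free of rank $\rho$. We assume that its Cox ring is a complete intersection:
\[
\Cox(X)=\C[x_1,\dots,x_N]/(G_1,\dots,G_c),\qquad N-c=\nu:=n+\rho .
\]
Here the $x_i$ are minimal homogeneous generators and the $G_l$ are homogeneous. The universal torsor $\cT$ is an open subset of $\Xb=\Spec\Cox(X)$ whose complement has codimension at least $2$.

Let $(D_\alpha)_{\alpha\in\mathfrak A}$ be the components of a strict normal crossings divisor, possibly empty. Choose integers $m_\alpha\geqslant2$ and put $\Delta=\sum(1-1/m_\alpha)D_\alpha$. If $\Phi_\alpha(x)$ is an equation of $D_\alpha$, the \emph{orbifold Cox ring} of $(X,\Delta)$ is the ring of functions on
\[
Y=\{(x,z)\in\Xb\times\A^{\mathfrak A}\ :\ \Phi_\alpha(x)=z_\alpha^{m_\alpha}\text{ for all }\alpha\}.
\]
It is graded by the group $\Pic(X,\Delta)$ obtained from $\Pic(X)$ by adjoining generators $\varepsilon_\alpha$ with the relations $m_\alpha\varepsilon_\alpha=[D_\alpha]$. The variety $Y$ is a normal complete intersection. Our only further hypothesis is the following.
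\begin{itemize}
\item[(H)] Every prime divisor over $Y$ whose centre lies in $\Sing Y$ has log discrepancy at least $3$.
\end{itemize}
For a toric variety with a toric boundary, $Y$ is an affine space and (H) is vacuous. For a complete intersection in a projective space with $\Delta=0$, it says that the Fano index is at least $3$.

\subsection*{Equidistribution in cohomology}

The class of a curve is an element $\beta$ of $\Pic(X)^\vee$. We write $\beta\to\infty$, or say that $\beta$ is \emph{large}, when $\beta$ lies in the dual of the effective cone and its distance to the boundary of that cone tends to infinity.

Suppose for a moment that $m_\alpha$ divides $D_\alpha\cdot\beta$ for all $\alpha$, so that $\beta$ assigns a degree to each coordinate of $Y$. Let $Z$ be the variety of polynomial maps $\A^1\to Y$ of these degrees whose leading coefficient is a given point $o\in Y$. Let $Y^\sst\subset Y$ be the preimage of $\cT$, and let $\mathrm F_s\subset\A^s$ be the space of $s$ distinct points on the line.

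\begin{thmintro}[see Theorem~\ref{thm-equi}]\label{intro-equi}
Assume \textup{(H)} and let $o$ be very general. For fixed $s$ and $k$, and for all large $\beta$ as above, the evaluation map
\[
\{(p,f)\in\mathrm F_s\times Z\ :\ f(p_i)\in Y^\sst\text{ for all }i\}\longrightarrow\mathrm F_s\times(Y^\sst)^s
\]
is an isomorphism on rational cohomology in degrees at most $k$.
\end{thmintro}

The full statement allows the twisted equations that Campana curves satisfy.

\subsection*{The principle for Campana curves}

For a point $x_0\in X$ outside the boundary, let $\Camp_\beta(x_0)$ be the constructible set of morphisms $f:\PP^1\to X$ of class $\beta$ such that $f(\infty)=x_0$ and every point of $f^*D_\alpha$ has multiplicity at least $m_\alpha$. Put
\[
\Gamma=\prod_\alpha\Z/m_\alpha,\qquad\gamma(\beta)=(D_\alpha\cdot\beta)_\alpha\in\Gamma,\qquad\kappa(\beta)=-(K_X+\Delta)\cdot\beta .
\]
We represent $\gamma\in\Gamma$ by integers $0\leqslant\gamma_\alpha<m_\alpha$. We set $\age\gamma=\sum\gamma_\alpha/m_\alpha$ and $D_\gamma=\bigcap_{\gamma_\alpha\neq0}D_\alpha$, with $D_0=X$.

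\begin{thmintro}\label{intro-main}
Assume \textup{(H)} and let $x_0$ be very general. As $\beta\to\infty$,
\[
[\Camp_\beta(x_0)]\,\LL^{-\kappa(\beta)}-\tau(\gamma(\beta))\longrightarrow0
\]
in the weight topology, where the $\tau(\gamma)$ are the non-zero motivic Tamagawa numbers of Definition~\ref{def-tau}. If $\Pic(X,\Delta)$ is torsion-free, they are given by the motivic Euler product
\begin{equation}\label{eq-euler}\tag{E}
\sum_{\gamma\in\Gamma}\tau(\gamma)\,e_\gamma=\prod_{p\in\A^1}\Big((1-\LL^{-1})^\rho\sum_{\gamma\in\Gamma}\frac{[D_\gamma]}{\LL^{\,n+\age\gamma}}\,e_\gamma\Big),
\end{equation}
where $(e_\gamma)$ is the basis of the group ring of $\Gamma$.
\end{thmintro}

For $\Delta=0$ the local factor is Peyre's $(1-\LL^{-1})^\rho[X]\LL^{-n}$. In general, setting $e_\gamma=1$ turns it into the usual volume of Campana arcs, because
\[
(\LL-1)\sum_{j\geqslant m_\alpha}\LL^{-j/m_\alpha}=\sum_{0\leqslant j<m_\alpha}\LL^{-j/m_\alpha}.
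\]
The limit has to depend on $\gamma(\beta)$, since the fractional part of $\kappa(\beta)$ does.

\begin{corintro}\label{intro-cor}
Theorem~\ref{intro-main} applies in the following cases.
\begin{enumerate}
\item $X$ is a smooth complete intersection of ample hypersurfaces in a product of projective spaces, the $D_\alpha$ are cut out by hypersurfaces, and the adjunction formula gives $-(K_X+\Delta)=\sum\iota_iH_i$ with all $\iota_i>2$, the $H_i$ being the hyperplane classes.
\item $X$ is the hyperplane $u_1+\dots+u_s=0$ of $\PP^{s-1}$, the $D_\alpha$ are the $s$ coordinate hyperplanes, all $m_\alpha$ equal $m$, and $s\geqslant m+3$.
\end{enumerate}
\end{corintro}

Case (1) includes the $m$-full values of every non-singular form of degree $k$ in $N>k(1-1/m)+2$ variables. That orbifold is log Fano only for $N>k(1-1/m)$. The orbifold of case (2) is log Fano only for $s\geqslant m+1$.

The number $3$ in (H) cannot be lowered. The cone over a smooth cubic threefold has minimal log discrepancy $2$. The covers of the six lines through $x_0$ give six components of dimension $\kappa(\beta)$, whereas \eqref{eq-euler} allows only one.

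In some respects Theorem~\ref{intro-main} is narrower than the toric theorem of \cite{Fai25}. The source curve is $\PP^1$ and carries a base point, the ground field is $\C$, and we filter by weight instead of dimension. The base point takes the place of the removal of accumulating subvarieties, which $X$ is allowed to contain. We obtain no rate of convergence, and no point count over a fixed finite field.

\subsection*{Ingredients of the proof}

Let $W$ be the polynomial vanishing at the marked points. We compare $Z$ with the variety $Z_M$ of polynomials that solve the equations modulo $W^M$, for which equidistribution is clear. The comparison has four steps.
\begin{itemize}
\item Both varieties are cones, and $Z$ is cut out in $Z_M$ by the expected number of equations. Artin's vanishing theorem lets us discard a subset of large codimension, and what is left is a local question.
\item Log discrepancies show that the solutions having high contact with the singular locus form such a subset.
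\item Near any other solution, approximate solutions have, in the limit $M\to\infty$, the local cohomology of exact holomorphic solutions on a disc. This comes from the Fujiwara--Gabber theorem.
\item Solutions on a large disc retract locally onto polynomial ones. This comes from Whitney's fibering theorem, and requires no lower bound on the freeness of the curves.
\end{itemize}
A sieve then yields Theorem~\ref{intro-main}. Its convergence is where we need the value $3$ in (H).

\subsection*{Relation to other works}

\subsubsection*{The motivic principle}
The principle is formulated in \cite{Fai23}, following a question of Peyre and using Bilu's Euler products \cite{Bil23}. It is known for toric varieties \cite{Bou09,Fai23,Fai25}, for equivariant compactifications of vector groups \cite{FaiThesis}, and for split quintic del Pezzo surfaces \cite{BFG26}. Bilu and Browning \cite{BB23} prove it in the weight topology for smooth hypersurfaces of degree $k$ in more than $2^k(k-1)$ variables. Burel \cite{Bur26} treats equidistribution on hypersurfaces of low degree. For based curves, Corollary~\ref{intro-cor} needs $k+3$ variables.

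\subsubsection*{Campana points and curves}
The conjecture over number fields is stated in \cite{PSTV21}, and its function field form is the subject of \cite{CLT26}. The earlier motivic results on Campana curves that we know of concern varieties with a dense group orbit \cite{FaiThesis,Fai25}. Over $\Q$, Browning and Yamagishi \cite{BY21} count $m$-full solutions of a linear equation when the number of terms is at least about $m^2$. As they do, we factor $m$-full elements and sum over twisted equations. That the resulting constant can differ from the predicted Euler product was observed by Shute \cite{Shu22}.

\subsubsection*{Topology of spaces of curves}
Cohen, Jones and Segal \cite{CJS00} proposed to compare holomorphic and continuous spheres. Beraldo \cite{Ber26} establishes such a comparison for all rationally connected varieties, also at a very general base point. He passes to a colimit under gluing maps, which does not determine the class of the moduli space in a given degree. Results in a given large degree include \cite{BS20}, by the circle method, and \cite{DLTT25}, by a homological sieve on quartic del Pezzo surfaces.

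\subsubsection*{Borrowed ideas}
Our cones are analogues of Zastava spaces \cite{FM99}. The finite-dimensional models of Section~\ref{sec-approx} adapt Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Dri02}. The link between contact loci and log discrepancies is that of \cite{EM04}. Substituting a function of $t$ for the parameter of a family of maps is the method of sprays from Oka theory \cite{Gro89}. The sieve is a sheaf-theoretic form of Vassiliev's resolution \cite{Vas92}.

\subsection*{Organisation of the paper}

Section~\ref{sec-tools} collects facts about Hodge structures and sheaves. Section~\ref{sec-cox} parametrises Campana curves and defines the Tamagawa numbers. The dimension estimates are in Section~\ref{sec-dim}, and the two local comparisons are in Sections~\ref{sec-approx} and~\ref{sec-discs}. Theorem~\ref{intro-equi}, Theorem~\ref{intro-main} and Corollary~\ref{intro-cor} are proved in Sections~\ref{sec-equi}, \ref{sec-count} and~\ref{sec-ex}.

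\subsection*{Convention}

Varieties may be reducible. Hypothesis (H) is in force in Sections~\ref{sec-cox}--\ref{sec-count}. We fix a countable algebraically closed field $k_0\subset\C$ over which our equations are defined, together with the countably many stratifications chosen in Section~\ref{sec-discs}. \emph{Very general} means generic over $k_0$. A very general $x_0\in X$ has a very general lift $o\in Y^\sst$, which we fix. By generic smoothness, any $k_0$-morphism from a smooth variety to $Y$ is a submersion along the fibre of $o$.

\section{Hodge classes, sieves and depth}\label{sec-tools}

\subsection{The weight topology}

Let $m$ be the least common multiple of the $m_\alpha$. Take the Grothendieck ring of graded-polarisable rational mixed Hodge structures, and adjoin an $m$-th root of $\LL=[\Q(-1)]$ of weight $2/m$. Let $\sR$ be the completion in which a sequence tends to $0$ when its weights tend to $-\infty$. A variety $V$ has the class $[V]=\sum(-1)^i[H^i_c(V)]$. The weight topology of \cite{Bil23} on the ring of varieties is induced by this realisation, so we work in $\sR$.

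For a bounded complex $E$ of mixed Hodge structures, put $\chi(E)=\sum(-1)^i[H^i(E)]$, and put $\chi(V)=\chi(R\Gamma(V,\Q))$. If $V$ is smooth of pure dimension $v$, then $H^i(V)$ has weights at least $i$, and the dual of $\chi(V)$ is $[V]\LL^{-v}$.

\begin{lemma}\label{lem-gap}
Let $E$ be a finite iterated extension of complexes $E_\lambda$. Suppose that $H^i(E)$ has weights at least $i$ for all $i$, and that each $H^k(E_\lambda)$ has weights at least $k$. Then
\[
\chi(E)\equiv\sum_\lambda\sum_{i<k}(-1)^i[H^i(E_\lambda)]\quad\text{modulo weights}\geqslant k .
\]
\end{lemma}

\begin{proof}
Taking the part of weight less than $k$ is an exact functor. It kills $H^k$ of every $E_\lambda$, hence of every intermediate extension. The long exact sequences therefore break in degree $k$, and the Euler characteristic of degrees less than $k$ is additive. The same functor kills $H^i(E)$ for $i\geqslant k$.
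\end{proof}

\subsection{M\"obius inversion}

Let $\pi:P\to V$ be a finite morphism, and let $j$ be the inclusion of $V\setminus\pi(P)$. Let $g_s:P^{[s]}\to V$ be the variety of $s$-tuples of distinct points in a fibre of $\pi$. We write $(-)^{\sgn}$ for the part on which the symmetric group acts by the sign.

\begin{lemma}\label{lem-mobius}
Put $\cF_s=(g_{s!}\Q)^{\sgn}$. There is a finite exact sequence
\[
0\to j_!\Q\to\cF_0=\Q\to\cF_1\to\cF_2\to\cdots
\]
It exhibits $j_!\Q$ as an iterated extension of the $\cF_s[-s]$ in the derived category of mixed Hodge modules.
\end{lemma}

\begin{proof}
A tuple with a repeated point is fixed by a transposition. So $\cF_s$ is also the sign part of the direct image from the whole fibre power of $P$, which is $\bigwedge^s\pi_*\Q$. The differential is the exterior product with the section $1$ of $\pi_*\Q$, and it is exact wherever that section is non-zero. It is an alternating sum of pull-backs between fibre powers. The sequence thus lies in the heart of the $t$-structure on complexes of mixed Hodge modules that lifts the standard one \cite[4.6]{Sai90}.
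\end{proof}

\subsection{Depth}

Let $\Lambda$ be $\Q$ or $\mathbf F_2$. A constructible complex $\cK$ of $\Lambda$-modules has \emph{depth at least $v$} if it lies in ${}^pD^{\geqslant v}$. We use the following standard facts \cite[\S\S2.2, 4.1, 4.2]{BBD82}. The second half of (D1) is a form of Artin's vanishing theorem.
\begin{itemize}
\item[(D1)] The constant sheaf on $\A^v$ has depth at least $v$. Restricting a complex to the zero set of $e$ functions lowers its depth by at most $e$.
\item[(D2)] Depth is not lowered by $Rj_*$ for an open immersion $j$, nor by $g^!$ for a quasi-finite morphism $g$.
\item[(D3)] If $\cK$ has depth at least $v$ on $V$, then $H^i(V,\cK)=0$ for $i<v-\dim V$.
\end{itemize}
We also use the \emph{contraction principle}. If a $\Gm$-action contracts an affine variety $V$ to a point and $\cK$ is equivariant, then $R\Gamma(V,\cK)$ is the stalk of $\cK$ at that point.

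\section{Twisted equations and motivic Tamagawa numbers}\label{sec-cox}

\subsection{The singular locus}

Put $r=c+|\mathfrak A|$. Let $\mathfrak d\subset\Cox(X)$ be the ideal of $r\times r$ minors of the matrix
\begin{equation}\label{eq-logjac}
\begin{pmatrix}\partial G/\partial x&0\\ \partial\Phi/\partial x&\operatorname{diag}(\Phi_\alpha)\end{pmatrix},
\end{equation}
and let $\Sigma\subset\Xb$ be its zero set. The normal crossings condition says that $\Sigma$ misses $\cT$. The variety $Y$ is finite over $\Xb$ and is cut out by $r$ equations in $\A^{\nu+r}$. Its singular locus is the preimage of $\Sigma$. Hence $Y$ is a normal complete intersection. It is a cone, so it is contractible and irreducible. We write $Y^\sm$ for its smooth locus.

\begin{lemma}\label{lem-conn}
For $i<4$ we have $H^i(Y,Y^\sm)=0$ and $H^i(Y^\sm,Y^\sst)=0$.
\end{lemma}

\begin{proof}
The second group vanishes because we remove a subset of codimension at least $2$ from a smooth variety. For the first, (D1)--(D3) reduce us to showing that a component $S$ of $\Sing Y$ has codimension $b\geqslant4$. Near the generic point of $S$, we can cut $Y$ out of a smooth variety by $e\geqslant1$ functions vanishing to order $2$ along $S$, where $e$ is the codimension of $Y$. For the pair formed by this smooth variety and $e\cdot Y$, the blow-up of $S$ has log discrepancy at most $(b+e)-2e$. Inversion of adjunction \cite[Theorem 1.1]{EM04} says that this pair and $Y$ have the same minimal log discrepancy along $S$. So $3\leqslant b-1$.
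\end{proof}

\subsection{Markings}

\begin{defn}
A \emph{marking} consists of a finite set $\mathfrak J$ and, for each $j\in\mathfrak J$, a degree $a_j\geqslant0$, integers $n_{\alpha j}\geqslant0$, and an open set $\Omega_j$ equal to $\Xb$, to $\Xb\setminus\Sigma$ or to $\cT$.
\end{defn}

Write $y=(x,z)$ and $|a|=\sum a_j$. A marking defines the system of $r$ polynomials
\[
F(w,y)=\Big(G_l(x),\ \ \Phi_\alpha(x)-z_\alpha^{m_\alpha}\prod_jw_j^{n_{\alpha j}}\Big)_{l,\alpha}.
\]
Unless otherwise stated, $w_j$ is a monic polynomial in $t$ of degree $a_j$, and $W=\prod w_j$. We shall meet many spaces of pairs $(w,y)$ in which $y$ is a function of $t$ known at least modulo $W$. In each of them, the superscript $\circ$ denotes the open subset where
\begin{equation}\label{eq-circ}
W\text{ is squarefree, and }x(p)\in\Omega_j\text{ for every root }p\text{ of }w_j .
\end{equation}

Let $\beta$ be in the interior of the dual of the effective cone. It gives $x_i$ the degree $\deg(x_i)\cdot\beta$ and gives $z_\alpha$ the degree $(D_\alpha\cdot\beta-\sum_jn_{\alpha j}a_j)/m_\alpha$. We call $\beta$ \emph{admissible} if these degrees $d=(d_i)$ are non-negative integers. The components of $F$ are then homogeneous for the weights $(a,d)$, say of degrees $e_l$. For a fixed marking, all $d_i$ and $e_l$ tend to infinity with $\beta$. Set
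\[
A=\{(w,y)\ :\ y\in\C[t]^{\nu+r},\ \deg y_i\leqslant d_i,\ F(w,y)=0\}.
\]
Taking the coefficients of $t^{d_i}$ gives a morphism $\lc:A\to Y$, and we put $Z=\lc^{-1}(o)$. Thus $Z$ is defined by $\sum e_l$ equations in an affine space of dimension $|a|+\sum d_i$. We have $-K_X=\sum\deg x_i-\sum\deg G_l$ by \cite[Proposition 3.3.3.2]{ADHL15}, so the expected dimension of $Z$ is
\begin{equation}\label{eq-v}
v=|a|+\sum d_i-\sum e_l=\kappa(\beta)+|a|-\sum_{\alpha,j}\frac{n_{\alpha j}a_j}{m_\alpha}.
\end{equation}

A homogeneous polynomial that does not vanish at $(1,o)$ gives, along each $f\in Z$, a polynomial in $t$ with fixed degree and fixed non-zero leading coefficient. This has two consequences. First, the variety of pairs $(f,p)$ with $x(p)\notin\cT$ is finite over $Z$. Second, let $\delta(f)$ be the monic greatest common divisor of the $r\times r$ minors of $\partial_yF$ along $f$. Then $\delta(f)$ is defined, and its degree is upper semicontinuous on $Z$.

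Multiplying the $z_\alpha$-column of $\partial_yF$ by $-z_\alpha/m_\alpha$, for each $\alpha$, gives \eqref{eq-logjac}. Hence
\begin{equation}\label{eq-delta}
\delta(f)\text{ divides }g(x(t))\text{ for every }g\in\mathfrak d .
\end{equation}
For the same reason, $\partial_yF$ has rank $r$ at every solution with $x\notin\Sigma$.

\subsection{Parametrisation of Campana curves}

A \emph{type} is a family $a=(a_\gamma)$ of non-negative integers indexed by $\Gamma\setminus\{0\}$. We view it as a marking, with $\Omega_\gamma=\cT$ and
\[
n_{\alpha\gamma}=m_\alpha+\gamma_\alpha\ \text{ if }\gamma_\alpha\neq0,\qquad n_{\alpha\gamma}=0\ \text{ otherwise}.
\]
Let $\supp\gamma$ be the set of $\alpha$ with $\gamma_\alpha\neq0$, and put
\[
\gamma(a)=\sum a_\gamma\gamma\in\Gamma,\qquad\vartheta(a)=\sum a_\gamma(|\supp\gamma|+\age\gamma-1)\geqslant|a|/m .
\]
Then $v=\kappa(\beta)-\vartheta(a)$. A large $\beta$ is admissible if and only if $\gamma(\beta)=\gamma(a)$. Let $M_{\beta,a}\subset Z^\circ$ be the open subset on which $x(\A^1)\subset\cT$.

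\begin{prop}\label{prop-param}
We have $[\Camp_\beta(x_0)]=\sum_a[M_{\beta,a}]$, where $a$ runs over the finitely many types for which $\beta$ is admissible.
\end{prop}

\begin{proof}
A morphism of class $\beta$ pulls $\cT$ back to a torsor on $\PP^1$ whose isomorphism class is determined by $\beta$. If $\infty$ maps to $x_0$, the image of $o$ in $\cT$ rigidifies this torsor. Such morphisms therefore correspond to polynomial maps $x:\A^1\to\cT$ with the prescribed degrees and leading coefficients.

Suppose that the morphism is a Campana curve. Let $w_\gamma$ be the product of the $t-p$ over the points $p$ where $(\ord_p\Phi_\alpha(x))_\alpha$ reduces to $\gamma$ in $\Gamma$. At such a point, $\ord_p\Phi_\alpha(x)-n_{\alpha\gamma}$ is a non-negative multiple of $m_\alpha$. So $\Phi_\alpha(x)=z_\alpha^{m_\alpha}\prod w_\gamma^{n_{\alpha\gamma}}$ for a unique $z_\alpha$ with the leading coefficient prescribed by $o$. Conversely, every point of $M_{\beta,a}$ arises in this way from exactly one Campana curve.
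\end{proof}

\subsection{Tamagawa numbers}

Fix a type $a$. For $w$ with $W$ squarefree and for $p\in\A^1$, put
\[
Y_{w,p}=\{y\ :\ F(w(p),y)=0,\ x\in\cT\}.
\]
These varieties form a smooth family of relative dimension $\nu$. We want the average over $w$ of the Euler product $\prod_pu_p$, where $u_p=[Y_{w,p}]\LL^{-\nu}$. Away from the roots of $W$ we write $u_p=1+u_p-1$ and expand. This gives the following definition.

\begin{defn}\label{def-tau}
Let $V_{i,j}$ be the smooth variety that parametrises a tuple $w$ with $W$ squarefree, distinct points $p_1,\dots,p_{i+j}$ that are not roots of $W$, and a point of $Y_{w,p}$ for each $p$ among $p_1,\dots,p_i$ and the roots of $W$. It carries an action of $\mathfrak S_i\times\mathfrak S_j$. Put
\[
\tau_{a,\ell}=\sum_{i+j=\ell}(-1)^j\,[V_{i,j}]^{1\boxtimes\sgn}\,\LL^{-|a|-\nu(|a|+i)},
\]
where the superscript selects an isotypic part of the cohomology. Then put
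\[
\tau_a=\sum_{\ell\geqslant0}\tau_{a,\ell},\qquad\tau(\gamma)=\sum_{\gamma(a)=\gamma}\LL^{-\vartheta(a)}\tau_a .
\]
\end{defn}

We show in Lemma~\ref{lem-model} that $\tau_{a,\ell}$ has weights at most $-\ell$, so both series converge. The part of $\tau_a$ of weight $0$ is then the number of components of $V_{0,0}$. This number is positive when $a$ is supported on the elements $\gamma$ with $|\supp\gamma|=1$, and $\tau_a=0$ when $V_{0,0}$ is empty. Hence $\tau(\gamma)\neq0$ for every $\gamma$.

\begin{prop}\label{prop-euler}
If $\Pic(X,\Delta)$ is torsion-free, then \eqref{eq-euler} holds.
\end{prop}

\begin{proof}
The diagonalisable group with character group $\Pic(X,\Delta)$ is connected, and it acts on each $Y_{w,p}$. Its subgroup $\prod\mu_{m_\alpha}$, which multiplies the $z_\alpha$ by roots of unity, therefore acts trivially on the cohomology of $Y_{w,p}$. By proper base change, we may replace each $Y_{w,p}$ by its quotient in Definition~\ref{def-tau}.

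This quotient is $\cT$ if $W(p)\neq0$, and it is $\cT|_{D_\gamma}\times\A^{\supp\gamma}$ if $w_\gamma(p)=0$. It no longer depends on $w$. So $\sum_a\LL^{-\vartheta(a)}\tau_ae_{\gamma(a)}$ is the expansion, in terms of labelled configuration spaces, of the Euler product with local factor
\[
[\cT]\LL^{-\nu}+\sum_{\gamma\neq0}[\cT|_{D_\gamma}]\,\LL^{|\supp\gamma|}\,\LL^{-1-\nu}\,\LL^{1-|\supp\gamma|-\age\gamma}\,e_\gamma .
\]
Finally, $[\cT|_{D_\gamma}]=(\LL-1)^\rho[D_\gamma]$.
\end{proof}

\section{Curves through a very general point}\label{sec-dim}

\begin{prop}\label{prop-dim}
For each marking there is a constant $C>0$ such that the following hold for all admissible $\beta$.
\begin{enumerate}
\item The set of $f\in Z$ for which $x$ maps at least $s$ points into $\Sigma$, and at least $s'$ other points outside $\cT$, has dimension at most $v+C-2s-s'$.
\item The set of $f\in Z$ with $\deg\delta(f)\geqslant b$ has dimension at most $v+C-b/C$.
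\item $Z$ is smooth of dimension $v$ at every $f$ for which $x(\A^1)$ misses $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Discrepancies along a curve.} Let $\omega$ be the residue $\nu$-form of the complete intersection $\Xb$, divided by $\prod\Phi_\alpha^{1-1/m_\alpha}$. It is multivalued, and its pull-back to $Y$ generates the canonical sheaf. It has weight $\kappa(\beta)$ under the one-parameter subgroup $\beta$.

Choose a resolution $X'\to\Xb$ with a strict normal crossings divisor $E=\sum E_i$ that contains the exceptional locus. We require the preimages of $\Xb\setminus\cT$ and of the divisors $\Phi_\alpha=0$ to be unions of components of $E$, and $\mathfrak d$ to become the ideal of a divisor supported on $E$. Write $A_i-1$ for the order of $\omega$ along $E_i$. We have $A_i>0$, because $Y$ is terminal by (H).

Let $f\in A$ be a solution for which $x(\A^1)$ is not contained in the image of $E$. If the lift of $x$ meets $E$ at $p$ with multiplicities $\mu_i$, put $A_p=\sum\mu_iA_i>0$. We claim that if moreover $W(p)\neq0$, then
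\begin{equation}\label{eq-Ap}
A_p\geqslant1,\qquad A_p\geqslant2\ \text{ if }x(p)\notin\cT,\qquad A_p\geqslant3\ \text{ if }x(p)\in\Sigma .
\end{equation}
Consider the monomial valuation of $\C(\Xb)$ with weights $\mu_i$. It takes integer values, and its value on $\Phi_\alpha$ is $\ord_p\Phi_\alpha(x)\in m_\alpha\Z$. Its extensions to the Kummer extension $\C(Y)$ therefore take integer values too. Such an extension is a positive integer multiple of the order along a prime divisor over $Y$, and its log discrepancy is $A_p$. Its centre has codimension at least $2$ if $x(p)\notin\cT$, and it lies in $\Sing Y$ if $x(p)\in\Sigma$. So \eqref{eq-Ap} follows from (H).

\emph{The dimension of a dominant family.} Let $S\subset A$ be an irreducible subvariety that dominates $Y$. Let $V$ be a smooth dense open subset of its image under $(w,x,z)\mapsto x$. Since $w$ and $x$ determine $z$ up to finitely many choices, $\dim S\leqslant\dim V+|a|$.

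At a general point $x\in V$, the tangent vectors to $V$ are sections of $\bigoplus_{i\leqslant N}\cO_{\PP^1}(d_i)$. They are tangent to $\Xb$ along $x$, and their leading coefficients span a space of dimension $\nu$. They therefore generate a subsheaf $\mathcal E$ of rank $\nu$. It is globally generated, so
\[
\dim V\leqslant h^0(\mathcal E)=\deg\mathcal E+\nu .
\]
The form $\omega$ is a multivalued section of $\det(\mathcal E)^\vee\otimes\cO(\kappa(\beta))$. It is regular at infinity and at the points that do not map to $E$.

We bound its order at the remaining points. After shrinking $V$ and making an \'etale base change, the family lifts to a morphism $V\times\A^1\to X'$. We may also assume that the points of contact with $E$ are functions $p$ on $V$, with constant multiplicities. Near such a point, a local equation $u_i$ of $E_i$ pulls back to a unit times $(t-p)^{\mu_i}$. For a tangent vector $\xi$ to $V$ we get
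\[
\frac{du_i}{u_i}(\xi)=-\frac{\mu_i\,dp(\xi)}{t-p}+\text{a regular function}.
\]
The polar part has rank at most one as a function of the pair $(i,\xi)$. A logarithmic $\nu$-form, evaluated on $\nu$ tangent vectors, thus has at most a simple pole. Hence $\omega$ has order at least $A_p-1$ on $\det\mathcal E$, and $\deg\mathcal E\leqslant\kappa(\beta)-\sum_p(A_p-1)$. We have proved that
\begin{equation}\label{eq-dim}
\dim S-\nu\leqslant\kappa(\beta)+|a|-\sum_p(A_p-1),
\end{equation}
where the sum is over the points of contact of a general member of $S$.

\emph{Proof of (1) and (2).} These sets are fibres over $o$ of constructible subsets of $A$ defined over $k_0$. A component $S$ of such a subset that meets the fibre dominates $Y$, and its fibre has dimension $\dim S-\nu$. By \eqref{eq-v}, $\kappa(\beta)-v$ depends only on the marking. Also, $W$ has at most $|a|$ roots.

In case (1), \eqref{eq-Ap} gives $\sum(A_p-1)\geqslant2s+s'-3|a|$. In case (2), choose $C'$ such that $\ord_{E_i}\mathfrak d\leqslant C'A_i$ for all $i$. Then \eqref{eq-delta} and \eqref{eq-Ap} give
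\[
\deg\delta(f)\leqslant C'\sum_{x(p)\in\Sigma}A_p\leqslant2C'\Big(|a|+\sum_p(A_p-1)\Big).
\]
Both assertions now follow from \eqref{eq-dim}.

\emph{Proof of (3).} The full Jacobian matrix of $F$ along $f$ is a surjection of vector bundles
\[
\bigoplus\cO(a_j)\oplus\bigoplus\cO(d_i)\longrightarrow\bigoplus\cO(e_l)
\]
on $\PP^1$. Let $\mathcal E'$ be its kernel. Partition $A$ into smooth $k_0$-varieties. The tangent vectors to the piece through $f$ are sections of $\mathcal E'$ whose values at infinity span $T_oY$. The vector fields $w_j\partial_{w_j}-\sum_\alpha(n_{\alpha j}/m_\alpha)z_\alpha\partial_{z_\alpha}$ supply the remaining directions. So $\mathcal E'$ is generated by its sections at infinity, and $H^1(\mathcal E'(-\infty))=0$. The equations of $Z$ therefore have independent differentials at $f$.
\end{proof}

\section{Approximate solutions and exact solutions}\label{sec-approx}

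Fix a marking. In this section and the next two, $\Lambda=\mathbf F_2$. For subsets $S''\subset S'$ of a topological space and a point $f$ of that space, put
\[
H_f^*(S',S'')=\varinjlim H^*(S'\cap V,S''\cap V;\Lambda),
\]
where $V$ runs over the neighbourhoods of $f$.

For $R>0$, let $\sB$ be the Banach algebra of series $\sum c_it^i$ with $\sum|c_i|R^i<\infty$. Whenever $\sB$ appears, our monic polynomials are understood to have their roots in $|t|<R$. Division with remainder by such a polynomial, and Weierstrass preparation, depend holomorphically on the data. Put
\[
\cH_M=\{(w,y)\ :\ y\in\sB^{\nu+r},\ W^M\text{ divides }F(w,y)\},
\]
and let $\cH_\infty$ be the subspace on which $F=0$.

\begin{prop}\label{prop-approx}
Given $b_0$ and $M$, there is an $M'\geqslant M$, independent of $\beta$, with the following property. If $f\in Z$ satisfies $\deg\delta(f)\leqslant b_0$ and the roots of $W\delta(f)$ lie in $|t|<R$, then the restriction map
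\[
H_f^*(\cH_M^\circ,\cH_\infty^\circ)\longrightarrow H_f^*(\cH_{M'}^\circ,\cH_\infty^\circ)
\]
is zero.
\end{prop}

\subsection{Finite-dimensional models}

Let $b\geqslant|a|$. Let $\cN_M=\cN_M(b)$ be the affine scheme of tuples $(w,q,y,B,h)$ of the following kind. The polynomial $q$ is monic of degree $b$ and divisible by $W$. The vectors $y$ and $h$, of sizes $\nu+r$ and $r$, and the $(\nu+r)\times r$ matrix $B$, have entries that are polynomials modulo $q^2$. They satisfy
\begin{equation}\label{eq-model}
\partial_yF(w,y)\,B\equiv q\,\mathrm{Id},\qquad F(w,y)\equiv W^Mh\pmod{q^2}.
\end{equation}
The closed subscheme $\cN$ defined by $h=0$ does not depend on $M$. The map $h\mapsto Wh$ is a morphism $\cN_{M+1}\to\cN_M$ that restricts to the identity on $\cN$.

We need the Fujiwara--Gabber theorem in its non-noetherian form \cite[Corollary 1.18(2)]{BM21}. It says that if a ring $S$ is henselian along a finitely generated ideal $I$, then a torsion \'etale sheaf on $\Spec S$ has the same cohomology on $\Spec S\setminus V(I)$ and on $\Spec\widehat S\setminus V(I)$, where $\widehat S$ is the $I$-adic completion.

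\begin{lemma}\label{lem-FG}
Given $b$ and $M$, there is an $M'\geqslant M$ such that $H_e^*(\cN_M^\circ,\cN^\circ)\to H_e^*(\cN_{M'}^\circ,\cN^\circ)$ is zero for all $e\in\cN(\C)$.
\end{lemma}

\begin{proof}
We write $j$ for the inclusion of the open subset \eqref{eq-circ} in any of our spaces. Let $\cC_M$ be the cone of
\[
(Rj_*\Lambda_{\cN_M^\circ})|_\cN\longrightarrow Rj_*\Lambda_{\cN^\circ}.
\]
Up to a shift, its stalks are the groups in the statement. By Artin's comparison theorem we may use the \'etale topology. The complex $\cC_M$ is bounded, and its cohomology sheaves are constructible, hence noetherian. It is therefore enough to show that $\cC=\varinjlim\cC_M$ is zero. We use induction on $b$.

Let $I$ be the ideal generated by the coefficients of the remainder of $W^{2b}$ modulo $q^2$. Outside $V(I)$, some root of $q$ is not a root of $W$. \'Etale locally we can then write $q=q_1q_2$, where $W$ divides $q_1$, and $q_2$ is non-constant and coprime to $q_1$. The data $(y,B,h)$ split into their residues modulo $q_1^2$ and modulo $q_2^2$.

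Modulo $q_2^2$ the $w_j$ are units, so $h$ is determined by $y$. After a further \'etale cover the $w_j$ have $m$-th roots modulo $q_2^2$. Rescaling the $z_\alpha$ and the corresponding rows of $B$ then removes $w$ from the equations modulo $q_2^2$. Thus, \'etale locally and compatibly in $M$, the pair $(\cN_M,\cN)$ has the form
\[
\big(\cN_M(\deg q_1)\times V,\ \cN(\deg q_1)\times V_0\big),
\]
where $V_0\subset V$ are independent of $M$. Condition \eqref{eq-circ} involves only the first factor. As $Rj_*$ commutes with taking a product with a variety, $\cC$ is locally pulled back from the same complex for $\deg q_1<b$. So $\cC$ is supported on $V(I)$.

Now let $\widetilde\cN=\varprojlim\cN_M$. The transition maps are affine, so $\cC$ is the cone of $(Rj_*\Lambda_{\widetilde\cN^\circ})|_\cN\to Rj_*\Lambda_{\cN^\circ}$. The ideal $\mathfrak h$ of $\cN$ in $\widetilde\cN$ is generated by the coefficients of the vectors $h=h_M$ of all levels. Since $h_M\equiv W^{2b}h_{M+2b}$ modulo $q^2$, we have
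\[
\mathfrak h=I\mathfrak h .
\]
The strictly henselian local rings of $\widetilde\cN$ and of $\cN$ at a point of $V(I)$ therefore have the same $I$-adic completion. By the Fujiwara--Gabber theorem, the local cohomology of a complex along $V(I)$ does not change when the complex is restricted from $\widetilde\cN$ to $\cN$. The same is true on open subsets.

Apply this to $Rj_*\Lambda$ on $\widetilde\cN$ and to $\Lambda$ on $\widetilde\cN^\circ$. Local cohomology commutes with $Rj_*$, so the map defining $\cC$ is an isomorphism on local cohomology along $V(I)$. Since $\cC$ is supported on $V(I)$, it is zero.
\end{proof}

\subsection{Newton's method}\label{ssec-newton}

Let $\cQ_M$ be the space of tuples $(w,q,y,B,h)$ satisfying \eqref{eq-model} in which $y$, $B$ and $h$ have entries in $\sB$. Let $\cQ_\infty$ be the subspace on which $h=0$. Division by $q^2$ identifies $\cQ_M$ and $\cQ_\infty$, locally, with products of $\cN_M$ and $\cN$ by Banach spaces.

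Let $f\in Z$, and take $b=|a|+\deg\delta(f)$. We show that the germ of $\cH_M$ at $f$ is a retract of a germ of $\cQ_M$, for $1\leqslant M\leqslant\infty$.

By the Smith normal form, there is a polynomial matrix $B_0$ with $\det(\partial_yF(f)B_0)=\delta(f)$. For $(w,y)\in\cH_M$ near $f$, write $\det(\partial_yF\,B_0)=u\delta$, with $\delta$ monic and $u\in\sB$ close to $1$. The formulas
\[
q=W\delta,\qquad B=Wu^{-1}B_0\operatorname{adj}(\partial_yF\,B_0),\qquad h=F/W^M
\]
define a continuous map from a neighbourhood of $f$ in $\cH_M$ to $\cQ_M$. The image $\tilde f$ of $f$ has polynomial entries.

In the other direction, take a point of $\cQ_M$ near $\tilde f$, and write $\partial_yF\,B=q\,\mathrm{Id}+q^2B'$. We look for $\eta\in\sB^r$ with $F(w,y+qB\eta)=W^Mh$. By Taylor's formula, this equation reads
\[
\eta+qB'\eta+S(\eta)=(W^Mh-F(w,y))/q^2 ,
\]
where $S$ is a polynomial in $\eta,w,q,y,B$ of order at least $2$ in $\eta$. Both $B'$ and the right-hand side vanish at $\tilde f$. By the implicit function theorem there is a unique small solution $\eta$, and it depends holomorphically on the data. Put
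\[
\mathrm{Newt}(w,q,y,B,h)=(w,\,y+qB\eta)\in\cH_M .
\]
This is a retraction, because $\eta=0$ when $F=W^Mh$. Both maps commute with the transition maps and with the inclusions of the spaces of index $\infty$. Neither changes $w$, nor $y$ modulo $W$, so both preserve \eqref{eq-circ}.

\begin{proof}[Proof of Proposition~\ref{prop-approx}]
Let $e\in\cN$ be the image of $\tilde f$. The retraction makes the system of groups $H_f^*(\cH_M^\circ,\cH_\infty^\circ)$ a direct summand of the system
\[
H^*_{\tilde f}(\cQ_M^\circ,\cQ_\infty^\circ)=H_e^*(\cN_M^\circ,\cN^\circ).
\]
Apply Lemma~\ref{lem-FG} for the finitely many $b\leqslant|a|+b_0$.
\end{proof}

\section{From discs to polynomials}\label{sec-discs}

We use the algebraic form of Whitney's fibering conjecture, first proved by Hardt and Sullivan. A stronger statement is \cite[Theorem 9.2]{PP17}.

\begin{thm}\label{thm-whitney}
Every finite family of algebraic subsets of a complex projective space has a compatible algebraic stratification with the following property. For each point $\xi$ of a stratum $S$, there are a neighbourhood $S_0$ of $\xi$ in $S$, a transversal slice $T_0$ at $\xi$, and a homeomorphism $\varphi$ from $S_0\times T_0$ onto a neighbourhood of $\xi$. Each map $\varphi(\,\cdot\,,\xi')$ is holomorphic and takes its values in a single stratum, and $\varphi(\,\cdot\,,\xi)$ is the inclusion of $S_0$.
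\end{thm}

Given a marking, an admissible $\beta$, and integers $b$ and $e$, let $Q$ be the affine variety of tuples $(w,q,y,B)$ that satisfy \eqref{eq-model} with $h=0$ and in which $y$ and $B$ are polynomials of degree less than $2b+e$. Let $A'\subset Q$ be the closed subset on which $(w,y)\in A$. For each of these countably many data, we fix a stratification as in Theorem~\ref{thm-whitney} that is compatible with $Q$, $Q^\circ$ and $A'$. These are the stratifications mentioned in the Convention.

\begin{prop}\label{prop-discs}
Let $f_*\in Z$ and let $R$ be large enough. The germ of $\cH_\infty$ at $f_*$ deformation retracts onto the germ of $Z$, by a homotopy that preserves $\cH_\infty^\circ$. In particular, $H^*_{f_*}(\cH_\infty^\circ)=H^*_{f_*}(Z^\circ)$.
\end{prop}

\begin{proof}
\emph{Step 1: a holomorphic family through every solution.} Take $b$ and $\tilde f_*$ as in \S\ref{ssec-newton}, and take $e$ so large that $\tilde f_*\in A'$. The stratum $S\subset A'$ through $\tilde f_*$ is submersive over $Y$ at this point, because $o$ is very general. Choose local coordinates on $S$ such that the subspace $\C^\nu$ of the first $\nu$ coordinates maps to $Y$ by a local isomorphism.

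Translation by a small $\sigma\in\C^\nu$ in the first variable of $\varphi$ moves all points of $Q$ near $\tilde f_*$. Division by $q^2t^e$ writes $\cQ_\infty$ locally as the product of $Q$ and a Banach space, and we let $\sigma$ act trivially on the second factor. For $f\in\cH_\infty$ near $f_*$, define $f_\sigma$ by lifting $f$ to $\cQ_\infty$, translating by $\sigma$, and applying $\mathrm{Newt}$. Then:
\begin{itemize}
\item $f_\sigma\in\cH_\infty$ is continuous in $(f,\sigma)$ and holomorphic in $\sigma$, and $f_0=f$;
\item if $f\in\cH_\infty^\circ$, then $f_\sigma\in\cH_\infty^\circ$ for all $\sigma$;
\item $(f_*)_\sigma$ lies in $A$ and does not depend on $R$, and $\sigma\mapsto\lc((f_*)_\sigma)$ is a local isomorphism onto $Y$.
\end{itemize}

The group $\C^{\mathfrak J}$ acts on $\mathfrak X=\{F=0\}\subset\A^{\mathfrak J}\times\A^{\nu+r}$. An element $\lambda$ fixes $x$, multiplies $w_j$ by $\exp(\lambda_j)$, and multiplies $z_\alpha$ by $\exp(-\sum_jn_{\alpha j}\lambda_j/m_\alpha)$. We let $\lambda$ act on $f_\sigma$, and from now on we write $\sigma$ for the pair $(\sigma,\lambda)$. It ranges over a small polydisc of dimension $\nu'=\nu+|\mathfrak J|$, which is the dimension of $\mathfrak X$ at its smooth point $(1,o)$.

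\emph{Step 2: letting the parameter depend on $t$.} For small $\zeta\in\sB^{\nu'}$, put
\[
f^\zeta(t)=f_{\zeta(t)}(t).
\]
Expanding $f_\sigma$ in powers of $\sigma$ and using Cauchy's estimates, we see that $f^\zeta$ has entries in $\sB$ and is holomorphic in $\zeta$. Both it and its derivative in $\zeta$ are continuous in $(f,\zeta)$. It takes its values in $\mathfrak X$, because each $f_\sigma$ does.

Choose an affine-linear map $\psi$ that restricts to a chart from a neighbourhood of $(1,o)$ in $\mathfrak X$ onto a ball in $\C^{\nu'}$, centred at $\psi(1,o)=0$. Write $t^{-(a,d)}$ for the operation that divides $w_j$ by $t^{a_j}$ and $y_i$ by $t^{d_i}$. It preserves $\mathfrak X$. Let $\Pi$ be the projection of an absolutely convergent Laurent series on $|t|=R$ onto its terms of non-negative degree. We consider the equation
\begin{equation}\label{eq-RH}
\Pi\,\psi\big(t^{-(a,d)}f^\zeta(t)\big)=0 .
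\end{equation}
It holds for $\zeta=0$ whenever $f\in Z$.

The derivative of the left-hand side in $\zeta$, at $(f_*,0)$, is $\zeta\mapsto\Pi(\Theta\zeta)$, where
\[
\Theta(t)=\partial_\sigma\psi\big(t^{-(a,d)}(f_*)_\sigma(t)\big)\big|_{\sigma=0}.
\]
By Step 1, $\Theta$ is a matrix of polynomials in $1/t$ that does not depend on $R$, and $\Theta(\infty)$ is invertible. We take $R$ so large that three conditions hold: $\Theta(\infty)^{-1}\Theta-\mathrm{Id}$ has norm less than $1$ on the circle $|t|=R$; the point $t^{-(a,d)}f_*(t)$ lies in the chart for $|t|\geqslant R$; and the roots of $W\delta(f_*)$ lie in $|t|<R/2$.

The derivative is then invertible. By the implicit function theorem with a continuous parameter, \eqref{eq-RH} has a unique small solution $\zeta_f$ for $f$ near $f_*$. It is continuous in $f$ and vanishes for $f\in Z$.

Put $g=f^{\zeta_f}$. By \eqref{eq-RH}, the function $\psi(t^{-(a,d)}g(t))$ extends holomorphically from the circle to its exterior, and it vanishes at infinity. By the maximum principle it stays in the ball. So $t^{-(a,d)}g(t)$ extends as well, with the value $(1,o)$ at infinity. Hence $g$ is entire and of polynomial growth, and $g\in Z$.

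\emph{Step 3: the homotopy.} For $0\leqslant u\leqslant1$, consider $f^{u\zeta_f}$. Weierstrass preparation writes its $j$-th coordinate as $\exp(\lambda_j)$ times a monic polynomial of degree $a_j$, with $\lambda_j\in\sB$ small. Let $g_u\in\cH_\infty$ be obtained by acting pointwise by $-\lambda$. Then $g_0=f$ and $g_1=g$, and the homotopy is constant on $Z$.

It remains to check that it preserves \eqref{eq-circ}. Let $f\in\cH_\infty^\circ$ and write $\zeta=u\zeta_f$. The polynomial $W$ of $f_\sigma$ is squarefree for all $\sigma$ in the polydisc. Its roots are therefore holomorphic functions $p_i(\sigma)$, everywhere distinct and of modulus less than $R/2$. Up to a unit, the polynomial $W$ of $g_u$ is
\[
\prod_i\big(t-p_i(\zeta(t))\big).
\]
By Rouch\'e's theorem each factor has exactly one zero in the disc, and this zero is simple. Two factors have no common zero. So $W$ is squarefree. If $p$ is a root of the polynomial $w_j$ of $g_u$, then $p$ is also a root of the polynomial $w_j$ of $f_{\zeta(p)}$. The two maps have the same $x$-coordinate at $p$, which therefore lies in $\Omega_j$.
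\end{proof}

\section{Equidistribution in cohomology}\label{sec-equi}

For a marking, let $J_M$ be the variety of pairs $(w,y)$ where $y$ is a vector of polynomials modulo $W^M$ with $F(w,y)\equiv0$. It does not depend on $\beta$. A point of $J_1^\circ$ is a tuple $w$ together with a solution of the equations above each root of $W$, subject to \eqref{eq-circ}.

\begin{thm}\label{thm-equi}
Fix a marking and an integer $k$. For all large admissible $\beta$, reduction modulo $W$ induces isomorphisms
\[
H^i(J_1^\circ,\Q)\longrightarrow H^i(Z^\circ,\Q)\qquad(i\leqslant k).
\]
\end{thm}

Theorem~\ref{intro-equi} is the case where all $a_j=1$, all $n_{\alpha j}=0$ and all $\Omega_j=\cT$.

\begin{proof}
By Proposition~\ref{prop-dim}(2), there is a $b_0$, independent of $\beta$, such that the closed subset of $Z$ on which $\deg\delta>b_0$ has dimension less than $v-k-3$. Let $Z'$ be its complement. Starting from $M_0=1$, use Proposition~\ref{prop-approx} to choose $M_1,\dots,M_{k+2}$ successively. Below, $M$ is one of these integers, and $\beta$ is so large that all $d_i$ and $e_l$ exceed $M_{k+2}|a|$.

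\emph{The approximating cones.} Let $Z_M\supset Z$ be defined like $Z$, with the equation $F=0$ replaced by the condition that $W^M$ divides $F$. Division by $W^M$ identifies $Z_M$ with the product of $J_M$ and an affine space.

The map $J_M^\circ\to J_1^\circ$ is an isomorphism on cohomology. To see this, write $J_M^\circ$ as the fibre product, over the space of the $w$, of the spaces of solutions modulo the $w_j^M$. If $\Omega_j\neq\Xb$, then $\partial_yF$ has rank $r$, and the $j$-th factor is a tower of affine space bundles over the one for $M=1$. If $\Omega_j=\Xb$, the $j$-th factor contracts to the section $y=0$, for every $M$, under a grading of $Y$ with positive weights. Thus
\begin{equation}\label{eq-ZM}
H^*(Z_M^\circ)=H^*(J_1^\circ).
\end{equation}

\emph{Contraction and depth.} On $Z$, consider the complexes
\[
\cK_M=(Rj_*\Lambda_{Z_M^\circ})|_Z,\qquad\cK_\infty=Rj_*\Lambda_{Z^\circ}.
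\]
The action $(w,y)\mapsto(\lambda^aw(t/\lambda),\lambda^dy(t/\lambda))$ of $\Gm$ preserves \eqref{eq-circ}. It contracts both $Z_M$ and $Z$ to the point $(t^a,t^do)$. Applying the contraction principle on each of them, we get
\begin{equation}\label{eq-contr}
H^*(Z,\cK_M)=H^*(Z_M^\circ,\Lambda).
\end{equation}

The variety $Z_M$ is defined by $rM|a|$ equations in an affine space of dimension $|a|+\sum d_i$. Inside it, $Z$ is defined by the $\sum e_l-rM|a|$ coefficients of $F/W^M$. By (D1) and (D2), $\cK_M$ has depth at least $v$, and so does $\cK_\infty$. By (D2) and (D3), their cohomology with supports in $Z\setminus Z'$ vanishes in degrees at most $k+3$. So restriction to $Z'$ does not change their cohomology in degrees at most $k+2$.

Let $\mathcal D_M$ be the cone of $\cK_M\to\cK_\infty$ on $Z'$. By \eqref{eq-ZM}, \eqref{eq-contr} and the five lemma,
\begin{equation}\label{eq-cones}
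H^i(Z',\mathcal D_1)\longrightarrow H^i(Z',\mathcal D_{M_{k+2}})\quad\text{is bijective for }i\leqslant k .
\end{equation}

\emph{The local comparison.} Up to a shift, the stalk of $\mathcal D_M$ at $f\in Z'$ is $H_f^*(Z_M^\circ,Z^\circ)$. For large $R$, this group equals $H_f^*(\cH_M^\circ,\cH_\infty^\circ)$. Indeed, the germs of $Z_M$ and $\cH_M$ are products of the same germ of $J_M$ with a ball, and Proposition~\ref{prop-discs} compares $Z$ with $\cH_\infty$. By Proposition~\ref{prop-approx}, each map $\mathcal D_{M_l}\to\mathcal D_{M_{l+1}}$ is therefore zero on cohomology sheaves.

These sheaves live in degrees at least $-1$. For $i\leqslant k$, the hypercohomology spectral sequence thus filters $H^i(Z',\mathcal D_M)$ with at most $k+2$ graded pieces, and each of our $k+2$ maps is zero on the graded pieces. So the map \eqref{eq-cones} is zero. It is also bijective, and hence $H^i(Z',\mathcal D_1)=0$ for $i\leqslant k$.

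It follows that $H^i(Z_1^\circ,Z^\circ;\mathbf F_2)=0$ for $i\leqslant k+1$. The integral homology of this pair is finitely generated, so the same vanishing holds over $\Q$. We conclude by \eqref{eq-ZM}.
\end{proof}

\section{Counting Campana curves}\label{sec-count}

Fix a type $a$, and write $U=Z^\circ$ for its marking. Let $U'\subset U$ be the open subset on which $x(\A^1)$ misses $\Sigma$. We have
\[
M_{\beta,a}\subset U'\subset U,
\]
and $U'$ is smooth of pure dimension $v$ by Proposition~\ref{prop-dim}(3). We pass from $U$ to $M_{\beta,a}$ by two M\"obius inversions.

\subsection{The terms of the sieve}

Let $s,s'\geqslant0$ and $\ell=s+s'$. Let $O$ be the variety that parametrises a solution $f\in U$ together with distinct points $p_1,\dots,p_s,p'_1,\dots,p'_{s'}$, none of them a root of $W$, such that $x(p'_j)\notin\Sigma$ for all $j$. Let $P_{s,s'}\subset O$ be the closed subset on which $x(p_i)\in\Sigma$ and $x(p'_j)\notin\cT$ for all $i$ and $j$. The projection $g:P_{s,s'}\to U$ is quasi-finite. Put
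\[
E_{s,s'}=R\Gamma(P_{s,s'},g^!\Q)^{\sgn\boxtimes\sgn}[\ell].
\]
Since $O\to U$ is smooth of relative dimension $\ell$, we have
\begin{equation}\label{eq-E}
H^i(E_{s,s'})=H^{i+3\ell}(O,O\setminus P_{s,s'})(\ell)^{\sgn\boxtimes\sgn}.
\end{equation}

For $I\subset\{1,\dots,s\}$ and $J\subset\{1,\dots,s'\}$, let $O_{I,J}\subset O$ be the open subset on which $x(p_i)\notin\Sigma$ for $i\in I$ and $x(p'_j)\in\cT$ for $j\in J$. The complement of $P_{s,s'}$ is covered by the $\ell$ sets $O_{I,J}$ with $|I|+|J|=1$, and the other $O_{I,J}$ are their intersections.

Each $O_{I,J}$ is the variety $Z^\circ$ of a larger marking, obtained by adding $\ell$ linear polynomials with zero exponents. Let $O^\loc_{I,J}$ be the variety $J_1^\circ$ of that marking. Define $E^\loc_{s,s'}$ by the right-hand side of \eqref{eq-E}, with the $O^\loc_{I,J}$ in place of the $O_{I,J}$. It does not depend on $\beta$. By Theorem~\ref{thm-equi} and the Mayer--Vietoris spectral sequence, for fixed $s$, $s'$ and $k$ and for large admissible $\beta$, there are isomorphisms of mixed Hodge structures
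\begin{equation}\label{eq-Eloc}
H^i(E^\loc_{s,s'})\simeq H^i(E_{s,s'})\qquad(i\leqslant k).
\end{equation}

\begin{lemma}\label{lem-model}
The group $H^i(E^\loc_{s,s'})$ has weights at least $i$, and it vanishes for $i<s+s'$. The dual of $\sum_{s+s'=\ell}\chi(E^\loc_{s,s'})$ is $\tau_{a,\ell}$. In particular, $\tau_{a,\ell}$ has weights at most $-\ell$.
\end{lemma}

\begin{proof}
Forgetting the solutions above the $\ell$ new points makes the pair that defines $E^\loc_{s,s'}$ a locally trivial bundle of pairs. Its fibre is $(Y,Y^\sm)^s\times(Y^\sm,Y^\sst)^{s'}$. By Lemma~\ref{lem-conn}, its cohomology vanishes in degrees less than $4\ell$. In view of \eqref{eq-E}, this is the stated vanishing.

As $Y$ is contractible, we may forget the solutions above the $p_i$ with $i\notin I$ without changing the cohomology of $O^\loc_{I,J}$. What remains is a smooth variety. The Mayer--Vietoris spectral sequence builds the cohomology of the pair in degree $i+3\ell$ from the groups $H^{i+3\ell-|I|-|J|}(O^\loc_{I,J})$. These have weights at least $i+2\ell$, which gives weights at least $i$ after the Tate twist.

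The same spectral sequence computes the Euler characteristic of the pair as the sum of the $(-1)^{|I|+|J|}\chi(O^\loc_{I,J})$. In this sum, the action of the stabiliser of $(I,J)$ is twisted by the signs of its permutations of $I$ and $J$. By Frobenius reciprocity, $\LL^\ell\chi(E^\loc_{s,s'})$ is a sum over the possible sizes of four groups of points. Each term is an isotypic part of $\chi(O^\loc_{I,J})$ with a sign, as follows.
\[
\begin{array}{l|cccc}
\text{group of points}&I&I^c&J&J^c\\ \hline
\text{fibre above each point}&Y^\sm&\text{a point}&Y^\sst&Y^\sm\\
\text{representation}&1&\sgn&1&\sgn\\
\text{sign per point}&+&-&+&-
\end{array}
\]
Now sum over $s+s'=\ell$. For $l>0$, the virtual representation
\[
\sum_{i+j=l}(-1)^j\operatorname{Ind}_{\mathfrak S_i\times\mathfrak S_j}^{\mathfrak S_l}(1\boxtimes\sgn)
\]
is zero. So the terms with $|I|+|J^c|>0$ cancel, and we are left with
\[
\sum_{s+s'=\ell}\chi(E^\loc_{s,s'})=\LL^{-\ell}\sum_{i+j=\ell}(-1)^j\chi(V_{i,j})^{1\boxtimes\sgn}.
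\]
Since $V_{i,j}$ is smooth of dimension $|a|+\ell+\nu(|a|+i)$, the dual of this class is $\tau_{a,\ell}$.
\end{proof}

\subsection{Curves of a fixed type}

\begin{prop}\label{prop-type}
As $\beta\to\infty$ with $\gamma(\beta)=\gamma(a)$, the class $[M_{\beta,a}]\LL^{-\kappa(\beta)+\vartheta(a)}$ tends to $\tau_a$.
\end{prop}

\begin{proof}
Fix $k\geqslant1$. Let $C$ be the constant of Proposition~\ref{prop-dim} for the marking $a$, and choose an integer $s_0>k+2C$.

Apply Lemma~\ref{lem-mobius} on $U'$ to the variety of pairs $(f,p)$ with $x(p)\notin\cT$, and then apply $R\mathrm{Hom}(-,\Q)$. This makes $R\Gamma(M_{\beta,a},\Q)$ a finite iterated extension of complexes $E'_{s'}$, defined like $E_{0,s'}$ but over $U'$. Over $U'$ the variety $O$ is smooth of dimension $v+s'$. By Proposition~\ref{prop-dim}(1), $P_{0,s'}$ has codimension at least $2s'-C$ in it. Formula \eqref{eq-E} then gives
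\[
H^i(E'_{s'})=0\qquad\text{for }i<s'-2C .
\]

For $s'<s_0$ we expand $E'_{s'}$ further. Extend the sheaf $\cF_{s'}$ by zero from $U'$ to $U$. The result is the tensor product of $j_!\Q_{U'}$ with $(g_!\Q)^\sgn$, where $g$ is the projection $P_{0,s'}\to U$. Resolve $j_!\Q_{U'}$ by Lemma~\ref{lem-mobius}, applied to the pairs $(f,p)$ with $x(p)\in\Sigma$. Such points $p$ are automatically distinct from the $p'_j$ and from the roots of $W$. So $E'_{s'}$ is a finite iterated extension of the $E_{s,s'}$.

The sheaf $\Q_U$ has depth at least $v$ by (D1), and $\dim P_{s,s'}\leqslant v+C-2s-s'$ by Proposition~\ref{prop-dim}(1). By (D2) and (D3),
\[
H^i(E_{s,s'})=0\qquad\text{for }i<s-C .
\]

Thus only the $E_{s,s'}$ with $s,s'<s_0$ have cohomology in degrees at most $k$. For large $\beta$, that cohomology is given by \eqref{eq-Eloc}. Since $M_{\beta,a}$ is smooth, Lemmas~\ref{lem-gap} and~\ref{lem-model} give
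\[
\chi(M_{\beta,a})\equiv\sum_{s+s'<k}\chi(E^\loc_{s,s'})\quad\text{modulo weights}\geqslant k .
\]
Dualising, we find that $[M_{\beta,a}]\LL^{-v}-\tau_a$ has weights at most $-k$.
\end{proof}

\subsection{Summing over the types}

\begin{proof}[Proof of Theorem~\ref{intro-main}]
Fix $k$, and use Proposition~\ref{prop-param} to write $[\Camp_\beta(x_0)]\LL^{-\kappa(\beta)}$ as a sum over types. By Proposition~\ref{prop-dim}(3), $M_{\beta,a}$ is empty or of dimension $\kappa(\beta)-\vartheta(a)$, for every $a$ and every admissible $\beta$. So the types with $2\vartheta(a)\geqslant k$ contribute only weights at most $-k$. By Lemma~\ref{lem-model}, the same is true of their contribution to $\tau(\gamma(\beta))$.

There are finitely many other types, because $\vartheta(a)\geqslant|a|/m$. Proposition~\ref{prop-type} applies to each of them. Hence the difference in Theorem~\ref{intro-main} has weights at most $-k$ for all large $\beta$. Formula \eqref{eq-euler} is Proposition~\ref{prop-euler}.
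\end{proof}

\begin{rem}
The part of $\tau(0)$ of weight $0$ is $1$. So for large $\beta$ with $\gamma(\beta)=0$, the set $\Camp_\beta(x_0)$ has dimension $\kappa(\beta)$ and has exactly one component of that dimension. When $\Delta=0$ it is smooth and irreducible, and every large class contains exactly one family of free rational curves.
\end{rem}

\section{Complete intersections in products of projective spaces}\label{sec-ex}

\begin{proof}[Proof of Corollary~\ref{intro-cor}]
(1) Let $X$ be cut out by $c$ ample hypersurfaces in $\prod\PP^{N_i-1}$. Since $\iota_i>2$, we have $N_i\geqslant c+3$. Either $X$ is a plane or $\dim X\geqslant3$. In both cases $\Pic(X)=\bigoplus\Z H_i$, by the Lefschetz theorem in the second.

Let $\Xb$ be the affine scheme defined by the same equations. The locus where the $i$-th block of variables vanishes has dimension $\sum_lN_l-N_i$, which is at most $\sum_lN_l-c-3$. Outside these loci, $\Xb$ is the universal torsor. So $\Xb$ is a normal complete intersection, and its ring of functions is $\Cox(X)$.

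The total space of $\bigoplus\cO_X(-H_i)$ is a resolution of $\Xb$. Its exceptional divisors $E_i$ and the preimages $\widetilde D_\alpha$ of the $D_\alpha$ have normal crossings. The form $\omega$ of Section~\ref{sec-dim} has order $\iota_i-1$ along $E_i$ and order $1/m_\alpha-1$ along $\widetilde D_\alpha$. A prime divisor over $Y$, with valuation $\mathrm v$, therefore has log discrepancy at least
\begin{equation}\label{eq-ex}
\sum_i\iota_i\,\mathrm v(E_i)+\sum_\alpha\frac{\mathrm v(\widetilde D_\alpha)}{m_\alpha}.
\end{equation}
If its centre lies in $\Sing Y$, then $\mathrm v(E_i)\geqslant1$ for some $i$, and \eqref{eq-ex} exceeds $2$. Log discrepancies over $Y$ are integers, because $Y$ is Gorenstein. So (H) holds.

(2) Here $X\simeq\PP^{s-2}$, and \eqref{eq-ex} is valid with a single divisor $E$ and $\iota=s/m-1$. Put $e=\mathrm v(E)\geqslant1$. The integer $\mathrm v(u_\alpha)=e+\mathrm v(\widetilde D_\alpha)$ is divisible by $m$, because $u_\alpha=z_\alpha^m$ on $Y$. Hence \eqref{eq-ex} is at least
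\[
-e+s\lceil e/m\rceil\geqslant(s-m)\lceil e/m\rceil\geqslant3 .\qedhere
\]
\end{proof}

\end{document}
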